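\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[subsection]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Zero}{Zero}
\DeclareMathOperator{\re}{Re}

\title{On connectedness of non-klt loci of measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a normal complex space, proper and K\"ahler over a base with connected fibres. Give the anti-canonical bundle of its smooth locus a semi-positively curved metric with arbitrary singularities. We prove that the non-klt locus of this metric meets each fibre in at most two connected components. If $X$ is compact and there are two components, they are the source and the sink of a holomorphic flow preserving the metric. In contrast with the case of pairs, this flow can be irrational. On a Fano manifold every real direction in a torus of automorphisms occurs. The proofs do not use the minimal model program.
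\end{abstract}

\maketitle

\section{\bf Introduction}

All spaces in this paper are connected complex analytic spaces.

The connectedness principle has an algebraic and an analytic form. In the algebraic form, due to Shokurov \cite{Sh} and Koll\'ar \cite{K}, the non-klt locus of a projective pair $(X,B)$ is connected when $-(K_X+B)$ is nef and big. In the analytic form, due to Nadel \cite{N}, the zero locus of the multiplier ideal of a K\"ahler current in $c_1(X)$ is connected. Both rest on a vanishing theorem, so both need strict positivity.

For pairs, the borderline case is understood. Koll\'ar and Kov\'acs \cite{KK} treated lc Calabi--Yau pairs and Ambro \cite{Am} treated the non-lc ones. Hacon and Han \cite{HH} conjectured that there are at most two components whenever $-(K_X+B)$ is nef. Birkar \cite{B} and Filipazzi--Svaldi \cite{FS} proved this, and showed that two components force a birational $\PP^1$-fibration in which they become sections. Das \cite{D} treats generalised pairs in the complex analytic setting.

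In these results on the borderline case the singularities are described on one log resolution. The currents in Nadel's theorem are much more general. Limits of anti-canonical divisors, limits of volume forms, and metrics with minimal singularities on a pseudo-effective $-K_X$ need not be resolved by any blowup. We determine what happens for such objects when strict positivity is dropped.

It is convenient to use measures. A \emph{semi-positive measure} on a normal space $X$ is a measure $\mu$ with no mass on $X_{\rm sing}$ which, in each coordinate ball of $X_{\rm reg}$, has the form
$$
\mu=e^{-\phi}\,d\lambda .
$$
Here $d\lambda$ is Lebesgue measure and $\phi\not\equiv-\infty$ is plurisubharmonic (psh). Its \emph{non-klt locus} is
$$
\Nklt(\mu)=\{x\in X\mid \mu(U)=\infty \text{ for every neighbourhood $U$ of $x$}\}.
$$
If $X$ is smooth, then $\mu$ is the same thing as a singular metric on $-K_X$ with semi-positive curvature, and $\Nklt(\mu)$ is the zero locus of the multiplier ideal $\cI(\mu)$ of that metric. On a compact K\"ahler manifold such measures exist exactly when $-K_X$ is pseudo-effective. If $(X,B)$ is a pair with $B\ge 0$, then any psh metric on $-(K_X+B)$ gives a semi-positive measure. When this metric is locally bounded, $\Nklt(\mu)=\Nklt(X,B)$.

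\bigskip
\textbf{Non-klt loci of semi-positive measures.}
A \emph{K\"ahler contraction} is a proper morphism $f\colon X\to Z$ of normal spaces such that $f_*\cO_X=\cO_Z$ and each point of $Z$ has a neighbourhood with K\"ahler preimage. Projective contractions are examples.

\begin{thm}\label{t-two}
Let $f\colon X\to Z$ be a K\"ahler contraction and let $\mu$ be a semi-positive measure on $X$. Then every fibre of $\Nklt(\mu)\to Z$ has at most two connected components. If some fibre has two, then $\Nklt(\mu)\to Z$ is surjective.
\end{thm}

Next we describe the disconnected case. For a torus $T=(\C^*)^r$ put $N_\R=\operatorname{Hom}(\C^*,T)\otimes\R\subset\operatorname{Lie}T$. Suppose $T$ acts faithfully, with a fixed point, on a compact K\"ahler manifold, and let $0\ne a\in N_\R$. As the real parameter $t$ tends to $-\infty$, respectively $+\infty$, the flow $\exp(ta)$ carries a general point into a connected submanifold, called the \emph{source}, respectively the \emph{sink}, of $a$.

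\begin{thm}\label{t-structure}
Let $X$ be a normal compact K\"ahler space and let $\mu$ be a semi-positive measure such that $\Nklt(\mu)$ is disconnected. Let $\pi\colon Y\to X$ be the functorial resolution and $\mu_Y$ the pullback of $\mu$. Then there exist a torus $T$ acting faithfully and compatibly on $Y$ and $X$, and $0\neq a\in N_\R$, such that
\begin{enumerate}
\item $\mu$ is invariant under $\exp(ta)$ for all $t\in\C$,
\item $\Nklt(\mu_Y)$ is the disjoint union of the source and the sink of $a$, and their images are the two connected components of $\Nklt(\mu)$,
\item $\mu$ is log canonical in the sense that, for every $\epsilon>0$,
$$
\int_Y \operatorname{dist}(y,\Nklt(\mu_Y))^{\epsilon}\,d\mu_Y<\infty .
$$
\end{enumerate}
\end{thm}

This can be read as a holomorphic counterpart of the Cheeger--Gromoll theorem on manifolds with two ends \cite{CG}. The direction $a$ need not be rational. Example \ref{e-irrational} gives a measure on $\PP^2$ whose non-klt locus is two points and which is invariant under no non-trivial $\C^*$-action.

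\begin{cor}\label{c-connected}
Let $\mu$ be a semi-positive measure on a compact K\"ahler manifold $X$. Then $\Nklt(\mu)$ is connected if $X$ has no non-trivial $\C^*$-action, or if $\cI(\mu)$ is not a radical ideal.
\end{cor}

On Fano manifolds Theorem \ref{t-structure} has a converse. Together they list all the disconnected sets which arise as non-klt loci.

\begin{thm}\label{t-converse}
Let $X$ be a Fano manifold, $T\subseteq\Aut(X)$ a torus, and $0\ne a\in N_\R$. Then there is a semi-positive measure, invariant under $\exp(\C a)$, whose non-klt locus is the union of the source and the sink of $a$.
\end{thm}

\textbf{Zero-dimensional non-klt loci.}
A single isolated non-klt point has global consequences.

\begin{thm}\label{t-point}
Let $\mu$ be a semi-positive measure on a compact K\"ahler manifold $X$, and let $V$ be the subspace defined by $\cI(\mu)$. Assume $V\neq\emptyset$. Then
\begin{enumerate}
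\item $H^q(X,\cO_X)\to H^q(V,\cO_V)$ is injective for every $q$,
\item if $V$ has an isolated point, then $H^q(X,\cO_X)=0$ for $q>0$ and $X$ is projective,
\item if $V$ has an isolated point and is disconnected, then $X$ is rational.
\end{enumerate}
\end{thm}

\textbf{Scope and method.}
A nef class need not contain a positive current with mild singularities \cite[Example 1.7]{DPS94}. So our theorems do not contain the nef case of \cite{B,FS,D}, and we do not prove a statement covering both cases. Nor do they address termination of flips, from which Hacon and Han derived their conjecture.

In place of a vanishing theorem we use the hard Lefschetz theorem of Demailly, Peternell and Schneider \cite{DPS01}, in the refined form proved by Wu \cite{W}. It turns a partition of the non-klt locus into a vector field preserving $\mu$, whose potential equals $0$ on one part and $1$ on the other. The idea of extracting a vector field from the borderline case of an $L^2$ estimate also appears in Berndtsson's work \cite{Be}. We then show that the semi-simple part of this field still preserves $\mu$, and that the extreme values of its potential are attained on the non-klt locus. This forces the two parts to be a source and a sink. The reduction of the relative case to a general fibre by torsion-freeness follows \cite{KK}.

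\bigskip
{\bf Plan of the paper.}
Section 2 collects the tools. Theorems \ref{t-two} and \ref{t-structure} and Corollary \ref{c-connected} are proved in Section 3. Section 4 contains the proofs of Theorems \ref{t-converse} and \ref{t-point}, and the irrational example.

\section{\bf Preliminaries}

\subsection{Resolutions}\label{ss-res}
Let $X$ be normal and let $\pi\colon Y\to X$ be its functorial resolution. It is projective over relatively compact open sets, it is an isomorphism over $X_{\rm reg}$, and $\pi^{-1}(X_{\rm sing})$ is a divisor. Every holomorphic vector field on $X_{\rm reg}$ extends to a holomorphic vector field on $Y$: it extends to $X$ by normality, and its local flows lift by functoriality (cf.\ \cite[Corollary 4.7]{GKK}). Conversely, by Blanchard's lemma, an action of a connected complex Lie group on $Y$ descends to $X$. Such an action therefore preserves $Y^\circ=\pi^{-1}(X_{\rm reg})$ and each exceptional prime divisor.

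Given a semi-positive measure $\mu$ on $X$, let $\mu_Y$ be the measure equal to $\mu$ on $Y^\circ$ and with no mass elsewhere. Its non-klt locus is defined as before. Since $\pi$ is proper,
$$
\Nklt(\mu)=\pi(\Nklt(\mu_Y)).
$$

\begin{lem}\label{l-F}
Over a relatively compact open subset of $X$ there is a divisor $F\ge0$ with support $Y\setminus Y^\circ$ such that locally on $Y$
$$
\mu_Y=|s_F|^2e^{-\psi}\,d\lambda ,
$$
where $s_F$ is a local equation of $F$ and $\psi$ is psh.
\end{lem}
\begin{proof}
Cover the given set by finitely many open sets $U$, each carrying a non-zero section $\sigma$ of the reflexive canonical sheaf. The function $\log(|\sigma|^2/\mu)$ is psh on $U_{\rm reg}$, so it is locally bounded above on $U$ by \cite{GR}. In coordinates on $Y$ write $\sigma=g\,dz$ with $g$ meromorphic, and $\mu_Y=e^{-\phi}d\lambda$. Then $\phi+\log|g|^2$ is locally bounded above.

Choose the coefficients of $F$ positive and at least the orders of all the forms $\sigma$. Then $\psi=\phi+\log|s_F|^2$ is psh on $Y^\circ$, and it is locally bounded above outside an analytic set of codimension at least two. Hence it extends to a psh function.
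\end{proof}

\subsection{Multiplier ideals}\label{ss-mult}
The functions $\psi$ are the weights of a semi-positively curved singular metric $h$ on $L=-K_Y+F$. Let $\cI$ be its multiplier ideal, which is coherent \cite{N}. We have $K_Y+L=F$, and the sections of $\cI(F):=\cI\otimes\cO_Y(F)$ are the sections of $\cO_Y(F)$ which, as functions, are locally in $L^2(\mu_Y)$. So $\Nklt(\mu_Y)$ is the support of the image of $1$ in $\cO_Y(F)/\cI(F)$. In particular it is analytic.

We often use the following remark. A continuous function or vector field which is locally in $L^2(\mu_Y)$ vanishes on $\Nklt(\mu_Y)$.

We need two known theorems. In both, $(L,h)$ is a line bundle with a semi-positively curved singular metric, with local weights $\psi$ and multiplier ideal $\cI$.

\begin{thm}[{\cite[Theorem 0.1]{DPS01}, \cite{W}}]\label{t-HL}
Let $(Y,\omega)$ be a compact K\"ahler manifold of dimension $n$. Every class in $H^q(Y,K_Y\otimes L\otimes\cI)$ is represented, in the $L^2$ Dolbeault complex, by $\omega^q\wedge s$ for some
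$$
s\in H^0(Y,\Omega_Y^{n-q}\otimes L\otimes\cI)
$$
which satisfies $\partial s=\partial\psi\wedge s$ in the sense of currents.
\end{thm}

The existence of $s$ is due to \cite{DPS01}, and the differential equation to \cite{W}.

\begin{thm}[\cite{M}]\label{t-TF}
Let $g\colon Y\to Z$ be a proper surjective morphism from a K\"ahler manifold to a reduced irreducible space. Then $R^qg_*(K_Y\otimes L\otimes \cI)$ is torsion-free for every $q$.
\end{thm}

\subsection{Vector fields and potentials}\label{ss-pot}
For the rest of this section $(Y,\omega)$ is a compact K\"ahler manifold. A \emph{potential} of a holomorphic vector field $\eta$ is a smooth complex function $u$ with
$$
\iota_\eta\omega=i\db u .
$$
It is unique up to a constant. It exists if $\eta$ has a zero. Indeed, every holomorphic $1$-form then vanishes on $\eta$, so the $\db$-closed form $\iota_\eta\omega$ is orthogonal to the harmonic forms. Replacing $\omega$ with $\omega+i\partial\db\rho$ replaces $u$ with $u+\eta(\rho)$. This does not change the values of $u$ on the zero locus $\Zero(\eta)$.

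By Fujiki \cite{F} and Lieberman \cite{L}, the vector fields having a zero form the Lie algebra of a connected linear algebraic group acting faithfully and meromorphically on $Y$. Thus, for each closed algebraic subgroup $G$ and projective compactification $\overline G$, the action extends to a meromorphic map $\overline G\times Y\dashrightarrow Y$. Moreover, the stabilisers of points are algebraic subgroups.

\begin{lem}\label{l-nil}
If $\nu$ generates a meromorphic action of the additive group $\C$, then $\nu$ has a potential vanishing on $\Zero(\nu)$.
\end{lem}
\begin{proof}
Let $\alpha\colon\C\times Y\to Y$ be the action and $p$ the projection to $Y$. Since $\alpha$ is meromorphic on $\PP^1\times Y$, the form $\alpha^*\omega$ extends to a closed positive current there. By the K\"unneth formula, its class differs from $p^*[\omega]$ by a multiple of the Fubini--Study class of $\PP^1$. Quasi-psh functions on a compact manifold are bounded above. So on $\C\times Y$ we can write
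$$
\alpha^*\omega=p^*\omega+i\partial\db\Psi ,
$$
where $\Psi$ is smooth and $\Psi(w,y)\le C\log(2+|w|)$.

Contracting with $\partial/\partial w$ shows that $u=\partial\Psi/\partial w|_{w=0}$ is a potential of $\nu$. If $y\in \Zero(\nu)$, then $\alpha$ and $p$ are constant on $\C\times\{y\}$, so $\Psi(\cdot,y)$ is harmonic. By the growth bound it is constant, hence $u(y)=0$.
\end{proof}

\subsection{Tori}\label{ss-tori}
Let $T$ be a non-trivial torus in the linear algebraic group of \ref{ss-pot}. Write $\operatorname{Lie}T=N_\R\oplus iN_\R$, and let $\re$ be the first projection. The maximal compact subgroup of $T$ is $T_c=\exp(iN_\R)$.

Assume $\omega$ is $T_c$-invariant. Then each $c\in N_\R$ has a real potential $m_c$, and
$$
\frac{d}{dt}\,m_c(\exp(tc)y)=2|c|^2(\exp(tc)y)\qquad (t\in\R).
$$
The function $m_c$ is Morse--Bott with critical set $\Zero(c)$, and its indices and coindices are even. Consequently its minimum set and its maximum set are connected \cite[Lemmas 2.1 and 2.2]{At}. For $c\ne0$ these are the source and the sink of $c$.

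\begin{lem}\label{l-sink}
Let $\eta\in\operatorname{Lie}T$ and $c=\re\eta$. Assume $\Zero(c)$ equals the fixed locus $Y^T$. Let $\mu_Y$ be a measure which is positive on non-empty open sets and invariant under $\exp(t\eta)$ for $t\in\R$. Then the sink of $c$ is contained in $\Nklt(\mu_Y)$.
\end{lem}
\begin{proof}
Let $y$ be a point of the sink. It is fixed by $T$. Choose holomorphic coordinates centred at $y$, unitary at $y$, in which $T_c$ acts diagonally with weights $\lambda_j$. Then
$$
\eta=\sum\langle\lambda_j,\eta\rangle z_j\frac{\partial}{\partial z_j},\qquad
m_c=m_c(y)+\sum\langle\lambda_j,c\rangle|z_j|^2+O(|z|^3).
$$
Since $y$ is a maximum, $\langle\lambda_j,c\rangle\le0$ for all $j$. Since $c\ne0$, we can assume $\langle\lambda_1,c\rangle<0$.

For $t\ge0$ the map $\exp(t\eta)$ therefore sends each small polydisc $D$, say of radius $r$, into itself, and it shrinks $|z_1|$ exponentially. So the open set $D\cap\{|z_1|>r/2\}$ has infinitely many disjoint translates in $D$. They all have the same positive measure, hence $\mu_Y(D)=\infty$.
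\end{proof}

\section{\bf Non-klt loci of semi-positive measures}

We begin with the absolute case. The main point is the following.

\begin{prop}\label{p-main}
Let $\mu$ be a semi-positive measure on a normal compact K\"ahler space $X$, and let $Y$ be the functorial resolution. Assume $\Nklt(\mu_Y)$ is the disjoint union of non-empty closed sets $V_0$ and $V_1$. Then there exist a torus $T$ as in \ref{ss-tori} and $0\ne a\in N_\R$ such that $\mu_Y$ is invariant under $\exp(\C a)$, $V_0$ is the source of $a$, and $V_1$ is its sink.
\end{prop}
\begin{proof}
Put $V=V_0\cup V_1$ and fix a K\"ahler form $\omega$ on $Y$. We use $F,\psi,L,\cI$ from Lemma \ref{l-F} and \ref{ss-mult}. In a chart of $Y^\circ$ we write $\mu_Y=e^{-\phi}d\lambda$, so that $\phi=\psi-\log|s_F|^2$.\\

\emph{Step 1.}
We construct a holomorphic vector field $\xi$ which vanishes on $V$ and has a potential equal to $j$ on $V_j$.

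Take a smooth function $\chi$ equal to $j$ near $V_j$. The support of $\db\chi$ is compact and disjoint from $V$, so it has finite measure. Hence $\db\chi$ defines a class in $H^1(Y,\cI(F))$. Apply Theorem \ref{t-HL} to this class.

Under the isomorphism $\Omega_Y^{n-1}\otimes L\simeq T_Y(F)$, the resulting section is locally
$$
s=s_F\,\iota_\xi(dz_1\wedge\dots\wedge dz_n),
$$
where $\xi\in L^2(\mu_Y)$ is a vector field holomorphic on $Y^\circ$. By \ref{ss-res}, $\xi$ is holomorphic on $Y$. Thus it vanishes on $V$, and so it has a potential $u$.

Under $K_Y+L=F$, the form $\omega\wedge s$ corresponds to a non-zero constant multiple of $\iota_\xi\omega$. After rescaling $\xi$ we get
$$
\db\chi=\db u+\db w\quad\text{on } Y^\circ
$$
for some $w\in L^2(\mu_Y)$. The function $\chi-u-w$ is holomorphic on $Y^\circ=X_{\rm reg}$. It is constant because $X$ is normal and compact. Adding this constant to $u$, we get $\chi-u\in L^2(\mu_Y)$. Since $\chi-u$ is continuous, it vanishes on $V$. Therefore
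$$
u|_{V_0}=0,\qquad u|_{V_1}=1 .
$$

\emph{Step 2.}
We show that $\mu_Y$ is invariant under $\exp(\C\xi)$.

Let $G$ be the Zariski closure of $\exp(\C\xi)$ in the linear algebraic group of \ref{ss-pot}. It is connected and commutative, and it preserves $Y^\circ$ and $F$. For $y$ in a chart of $Y^\circ$ and $g\in G$ put
$$
H_y(g)=\phi(gy)-\log|\Jac g(y)|^2 ,
$$
computed in any chart around $gy$. Thus $g^*\mu_Y=e^{-H_y(g)}d\lambda$ at $y$, and $H$ is psh in $(g,y)$.

On $Y^\circ$ the equation $\partial s=\partial\psi\wedge s$ reads
$$
\sum_j\frac{\partial\xi^j}{\partial z_j}=\xi(\phi).
$$
This says that $\partial H_y(\exp(t\xi))/\partial t=0$ as a distribution in $(t,y)$. Since $H$ is real, the derivative with respect to $\bar t$ vanishes too. So $\mu_Y$ is invariant under $\exp(\C\xi)$. Psh functions which agree almost everywhere are equal, hence
$$
H_y(\exp(t\xi)g)=H_y(g)\quad\text{for all } t,\ g,\ y .
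$$

\emph{Step 3.}
We show that the semi-simple part of $\xi$ also preserves $\mu_Y$.

Write $G=T\times U$, where $T$ is a torus and $U$ is trivial or the additive group. Write $\xi=\zeta+\nu$ accordingly. No proper subtorus of $T$ has $\zeta$ in its Lie algebra. If $\nu=0$ there is nothing to prove, so assume $\nu\ne0$ and put $g_w=\exp(w\nu)$.

For almost every $y\in Y^\circ$ we have $\phi(y)>-\infty$, and the meromorphic map
$$
\PP^1\times Y\dashrightarrow Y,\qquad (w,y')\mapsto g_wy'
$$
is holomorphic near $\PP^1\times\{y\}$. Fix such a point $y$.

Fix also a smooth metric on $\cO_Y(F)$, and consider the smooth form $\Theta=\|s_F\|^2\omega^n$. The function $\psi$ is locally bounded above, and the compact group $T_c$ preserves $F$. So there is $\delta>0$ such that
$$
k^*\mu_Y\ge\delta\,\Theta\quad\text{for all } k\in T_c .
$$
Up to a constant, the density of $g_w^*\Theta$ at $y$ is the squared norm of
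$$
s_F(g_wy)\otimes (g_w)_*\Big(\frac{\partial}{\partial z_1}\wedge\dots\wedge\frac{\partial}{\partial z_n}\Big).
$$
As $w$ varies, this is a holomorphic section of a line bundle on $\PP^1$ with no zero on $\C$. Its norm is thus bounded below by a negative power of $2+|w|$. Combining this with Step 2 gives
$$
H_y(k\exp(w\zeta))=H_y(kg_{-w})\le C\log(2+|w|)
$$
for all $k\in T_c$ and $w\in\C$.

The function $H_y$ is psh on $T$ and finite at the identity. So $\max_{k\in T_c}H_y(k\exp c)$ is a convex function of $c\in N_\R$. Since $w\mapsto\re(w\zeta)$ is $\R$-linear, the function
$$
M(w)=\max_{k\in T_c}H_y(k\exp(w\zeta))
$$
is convex on $\C$. It has sublinear growth, so it is constant.

It follows that $w\mapsto H_y(\exp(w\zeta))$ is subharmonic and bounded above on $\C$, hence constant. This holds for almost every $y$. Therefore $\mu_Y$ is invariant under $\exp(\C\zeta)$.\\

\emph{Step 4.}
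We express the values of $u$ on $V$ in terms of $\zeta$.

Replace $\omega$ with its average under $T_c$. By \ref{ss-pot}, $\xi$ still has a potential equal to $j$ on $V_j$. Stabilisers are algebraic, so $V$ is fixed pointwise by $G$. By Lemma \ref{l-nil}, $\nu$ has a potential vanishing on $V$. Subtracting it, we get a potential of $\zeta$ equal to $j$ on $V_j$. In particular $\zeta\ne0$.

Write $\zeta=a+ib$ with $a,b\in N_\R$. For suitable real potentials $m_a,m_b$ we then have
$$
m_a+im_b=j\quad\text{on } V_j .
$$

\emph{Step 5.}
We show that $b=0$ and identify $V_0$ and $V_1$.

For $\theta\in[0,2\pi)$ put
$$
c_\theta=\re(e^{i\theta}\zeta)=(\cos\theta)a-(\sin\theta)b,\qquad
m_\theta=(\cos\theta)m_a-(\sin\theta)m_b .
$$
The infinitesimal stabilisers $\{c\in N_\R\mid c(y)=0\}$, for $y\in Y$, form a finite set of rational subspaces of $N_\R$. None of them, other than $N_\R$ itself, contains both $a$ and $b$. So $\Zero(c_\theta)=Y^T$ for all but finitely many $\theta$.

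For such $\theta$, Step 3 allows us to apply Lemma \ref{l-sink} to $\eta=e^{i\theta}\zeta$. It shows that $m_\theta$ attains its maximum on $V$. By Step 4,
$$
\max_Y m_\theta=\max\{0,\cos\theta\}.
$$
By continuity this holds for every $\theta$. Taking $\theta=\pi/2$ and $\theta=3\pi/2$ gives $m_b=0$, so $b=0$ and $\zeta=a$. Taking $\theta=0$ and $\theta=\pi$ gives $0\le m_a\le1$. Thus $V_0$ is contained in the source of $a$ and $V_1$ in its sink.

Finally $\Zero(a)=Y^T$ because $a=\zeta$. By Lemma \ref{l-sink} applied to $\pm a$, both the source and the sink are contained in $V$. They are disjoint, so they equal $V_0$ and $V_1$ respectively.
\end{proof}

\begin{proof}(of Theorem \ref{t-structure})
Since $\Nklt(\mu)$ is disconnected, so is $\Nklt(\mu_Y)$. Apply Proposition \ref{p-main}. The action of $T$ descends to $X$ by \ref{ss-res}. The source and the sink are connected, so their images are the two components of $\Nklt(\mu)$. This gives (1) and (2).

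We prove (3) near the source, the sink being similar. Let $m=m_a$, which vanishes exactly on the source, and let $g_t=\exp(ta)$. As $m$ is Morse--Bott, both $m$ and $|a|^2$ are comparable, near the source, to the squared distance to it. So there are $0<\alpha<\beta$ and a small $\delta>0$ such that
$$
\alpha m\le 2|a|^2\le\beta m\quad\text{on }\{m\le\delta e^\beta\}.
$$
The compact set $D=\{\delta e^{-\beta}\le m\le\delta\}$ does not meet $\Nklt(\mu_Y)$, so it has finite measure. By the formula for the derivative of $m$ in \ref{ss-tori}, the sets $g_{-k}(D)$, for integers $k\ge0$, cover $\{0<m\le\delta\}$, and $m\le\delta e^{-\alpha k}$ on $g_{-k}(D)$. By invariance,
$$
\int_{\{m\le\delta\}}m^{\epsilon/2}\,d\mu_Y\le\mu_Y(D)\sum_{k\ge0}(\delta e^{-\alpha k})^{\epsilon/2}<\infty .\qedhere
$$
\end{proof}

\begin{proof}(of Corollary \ref{c-connected})
Assume $\Nklt(\mu)$ is disconnected. By Theorem \ref{t-structure}, a non-trivial torus acts faithfully on $X$. By part (3), every local holomorphic function vanishing on $\Nklt(\mu)$ belongs to $\cI(\mu)$, so this ideal is radical.
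\end{proof}

\begin{proof}(of Theorem \ref{t-two})
Assume that the fibre of $\Nklt(\mu)$ over $z$ has $r\ge2$ connected components. We shrink $Z$ to a connected neighbourhood of $z$. This is harmless for surjectivity, because the image of $\Nklt(\mu)$ is analytic and $Z$ is irreducible.

By properness, we can assume $\Nklt(\mu)$ is the disjoint union of closed sets $W_1,\dots,W_r$, each meeting $f^{-1}(z)$. We can also assume that the resolution $Y$ is K\"ahler and that $F$ and $\cI$ are defined on it. Put $g=f\pi$, $V=\Nklt(\mu_Y)$ and $V_j=V\cap\pi^{-1}(W_j)$.\\

\emph{Step 1.}
We show that each $V_j$ maps onto $Z$.

Let $Q=\cO_Y(F)/\cI(F)$. The section $1$ of $Q$ has support $V$. So it is a sum of sections $e_j$, where $e_j$ has support $V_j$. Since $F$ is exceptional, $g_*\cO_Y(F)=\cO_Z$, and we have an exact sequence
$$
\cO_Z\to g_*Q\to R^1g_*\cI(F).
$$
The last sheaf is torsion-free by Theorem \ref{t-TF}.

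Suppose $g(V_j)\ne Z$. Then the germ of $e_j$ at $z$ is torsion, so it is the image of some $\rho\in\cO_{Z,z}$. Over a neighbourhood of $z$, the function $g^*\rho-1$ is locally in $L^2(\mu_Y)$ along $V_j$, and $g^*\rho$ is locally in $L^2(\mu_Y)$ along $V_k$ for $k\ne j$. This gives both $\rho(z)=1$ and $\rho(z)=0$, a contradiction.\\

\emph{Step 2.}
We restrict to a general fibre.

For $t\in Z$ outside a set of measure zero, the following hold:
\begin{enumerate}
\item[(a)] $t\in Z_{\rm reg}$, $g$ is smooth over $t$, $F$ does not contain the connected fibre $Y_t$, and $X_{\rm sing}\cap X_t$ has codimension at least two in $X_t$,
\item[(b)] $\psi|_{Y_t}\not\equiv-\infty$, and its multiplier ideal is $\cI\cdot\cO_{Y_t}$,
\item[(c)] the cokernel of $1\colon\cO_Y\to Q$ is flat over $Z$ along $Y_t$.
\end{enumerate}
In (b), one inclusion follows from Fubini's theorem applied to local generators of $\cI$, and the other from the Ohsawa--Takegoshi theorem \cite{OT}. Condition (c) is generic flatness.

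Fix such a point $t$. Dividing $\mu_Y$ by a coordinate volume form on $Z$ and restricting gives a measure $\mu_t$ on $Y_t$. By (b), $\Nklt(\mu_t)$ is the support of the section $1$ of $Q|_{Y_t}$. By (c), the inclusion $\cO_Y\cdot1\subseteq Q$ stays injective after restriction to $Y_t$. Hence $\Nklt(\mu_t)=V\cap Y_t$.

Let $\widetilde X_t$ be the normalisation of $X_t$, which is a compact K\"ahler space. By (a), and because psh functions extend across analytic sets of codimension two, $\mu_t$ defines a semi-positive measure on $\widetilde X_t$. Its non-klt locus maps onto the disjoint union of the sets $W_j\cap X_t$. These are non-empty by Step 1, so this locus has at least $r$ connected components. Theorem \ref{t-structure} now gives $r=2$.
\end{proof}

\section{\bf Existence, and zero-dimensional non-klt loci}

\begin{proof}(of Theorem \ref{t-converse})
Replacing $T$ with the smallest subtorus whose Lie algebra contains $a$, we can assume $\Zero(a)=X^T$. Choose a smooth $T_c$-invariant metric of positive curvature on $-K_X$, and let $\mu_0$ be the corresponding volume form. Put $g_t=\exp(ta)$, and in a coordinate ball write
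$$
g_t^*\mu_0=e^{-H(t,x)}d\lambda .
$$
The function $H$ is psh in $(t,x)$ and independent of the imaginary part of $t$. By Kiselman's minimum principle \cite{Ki}, $\phi(x)=\inf_{t\in\R}H(t,x)$ is psh or identically $-\infty$. The local expressions $e^{-\phi}d\lambda$ glue to a measure $\mu$ which is invariant under $\exp(\C a)$.

For real $t$, the derivative $\partial H/\partial t$ is the value at $g_tx$ of a fixed smooth function on $X$. So it is bounded, and there is a constant $C$ with
$$
\mu\le C\int_\R g_t^*\mu_0\,dt .
$$
Using \ref{ss-tori} we obtain
$$
\int_X|a|^2d\mu\le C\int_X\int_\R|a|^2(g_{-t}x)\,dt\,d\mu_0(x)\le \frac C2\,(\max m_a-\min m_a)\,\mu_0(X).
$$
Hence $\phi\not\equiv-\infty$, so $\mu$ is semi-positive, and $\Nklt(\mu)\subseteq\Zero(a)$.

By Lemma \ref{l-sink}, $\Nklt(\mu)$ contains the source and the sink. These are distinct connected components of $\Zero(a)$, hence of $\Nklt(\mu)$. By Theorem \ref{t-two} there are no other components.
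\end{proof}

\begin{exa}\label{e-irrational}
Let $z_1,z_2$ be the coordinates on the torus of $\PP^2$. Put $x_j=\log|z_j|$ and $\ell=x_2-\sqrt2\,x_1$. For small $\epsilon>0$ let
$$
\mu=e^{-\epsilon|\ell|}\,\frac{d\lambda}{|z_1z_2|^2}.
$$
In each of the three standard charts, with coordinates $w_1,w_2$, the weight of $\mu$ is the maximum of two functions of the form $c_1\log|w_1|+c_2\log|w_2|$ with $c_1,c_2>0$. So $\mu$ is semi-positive.

Its image in the $(x_1,x_2)$-plane is a multiple of $e^{-\epsilon|\ell|}dx_1dx_2$. This has infinite mass near either end of the line $\ell=0$, and finite mass outside any conical neighbourhood of that line. Therefore $\Nklt(\mu)$ consists of the two torus-fixed points corresponding to the two ends.

A connected group of automorphisms preserving $\mu$ preserves its curvature current. So it preserves the three coordinate lines, which form the set where the Lelong numbers are positive, and thus it lies in the torus. It also preserves the hypersurface $\ell=0$, which is the support of the current in the torus. As $\sqrt2$ is irrational, no non-trivial $\C^*$-action does this. The flow in Theorem \ref{t-structure} is generated by a real multiple of $z_1\partial/\partial z_1+\sqrt2\,z_2\partial/\partial z_2$.
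\end{exa}

\begin{proof}(of Theorem \ref{t-point})
(1) Put $\cI=\cI(\mu)$. It is enough to show that $H^q(X,\cI)\to H^q(X,\cO_X)$ is zero. Apply Theorem \ref{t-HL} with $L=-K_X$. Any class in the image is then represented by the smooth $(0,q)$-form $\gamma$ obtained by contracting $\omega^q$ with some
$$
\xi\in H^0(X,\textstyle\bigwedge^qT_X\otimes\cI).
$$
Let $\sigma$ be a holomorphic $q$-form. The pointwise inner product of $\gamma$ with $\bar\sigma$ is a constant multiple of $\sigma(\xi)$. This is a holomorphic function on $X$ vanishing on $V\neq\emptyset$, so it is zero. Thus $\gamma$ is orthogonal to all harmonic $(0,q)$-forms, and its class vanishes.

(2) Let $x$ be an isolated point of $V$. If $V$ is connected, it is zero-dimensional, and (1) gives the vanishing. Otherwise, by Theorem \ref{t-structure}, we can assume that $x$ is the sink of a vector field $a$. Holomorphic forms on $X$ are invariant under connected groups of automorphisms. The flow of $a$ contracts a neighbourhood of $x$ linearly to $x$, so every holomorphic form of positive degree is zero. By Hodge symmetry we again get $H^q(X,\cO_X)=0$ for $q>0$. In both cases $X$ is projective by Kodaira's embedding theorem.

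(3) Keep the notation of the disconnected case. All the weights of $a$ on the tangent space at $x$ are negative. We can assume $T$ is the smallest torus with $a\in\operatorname{Lie}T$, so that $T$ fixes $x$. A rational element of $N_\R$ close to $a$ then defines a $\C^*$-action on the projective manifold $X$ with only negative weights at $x$. By \cite{BB}, the points attracted to $x$ form a Zariski open set isomorphic to affine space. Hence $X$ is rational.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Am} F. Ambro, \emph{An injectivity theorem}, Compos. Math. 150 (2014).

\bibitem{At} M. F. Atiyah, \emph{Convexity and commuting Hamiltonians}, Bull. London Math. Soc. 14 (1982).

\bibitem{Be} B. Berndtsson, \emph{A Brunn--Minkowski type inequality for Fano manifolds and some uniqueness theorems in K\"ahler geometry}, Invent. Math. 200 (2015).

\bibitem{BB} A. Bia{\l}ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. 98 (1973).

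\bibitem{B} C. Birkar, \emph{On connectedness of non-klt loci of singularities of pairs}, arXiv preprint (2020).

\bibitem{CG} J. Cheeger, D. Gromoll, \emph{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. 6 (1971).

\bibitem{D} S. Das, \emph{Connectedness principle in the complex analytic setting}, arXiv:2611.34654.

\bibitem{DPS94} J.-P. Demailly, T. Peternell, M. Schneider, \emph{Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. 3 (1994).

\bibitem{DPS01} J.-P. Demailly, T. Peternell, M. Schneider, \emph{Pseudo-effective line bundles on compact K\"ahler manifolds}, Internat. J. Math. 12 (2001).

\bibitem{FS} S. Filipazzi, R. Svaldi, \emph{On the connectedness principle and dual complexes for generalized pairs}, Forum Math. Sigma 11 (2023).

\bibitem{F} A. Fujiki, \emph{On automorphism groups of compact K\"ahler manifolds}, Invent. Math. 44 (1978).

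\bibitem{GR} H. Grauert, R. Remmert, \emph{Plurisubharmonische Funktionen in komplexen R\"aumen}, Math. Z. 65 (1956).

\bibitem{GKK} D. Greb, S. Kebekus, S. Kov\'acs, \emph{Extension theorems for differential forms and Bogomolov--Sommese vanishing on log canonical varieties}, Compos. Math. 146 (2010).

\bibitem{HH} C. Hacon, J. Han, \emph{On a connectedness principle of Shokurov--Koll\'ar type}, Sci. China Math. 62 (2019).

\bibitem{Ki} C. O. Kiselman, \emph{The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. 49 (1978).

\bibitem{K} J. Koll\'ar et al., \emph{Flips and abundance for algebraic threefolds}, Ast\'erisque 211 (1992).

\bibitem{KK} J. Koll\'ar, S. Kov\'acs, \emph{Log canonical singularities are Du Bois}, J. Amer. Math. Soc. 23 (2010).

\bibitem{L} D. Lieberman, \emph{Compactness of the Chow scheme: applications to automorphisms and deformations of K\"ahler manifolds}, Lecture Notes in Math. 670, Springer (1978).

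\bibitem{M} S. Matsumura, \emph{Injectivity theorems with multiplier ideal sheaves for higher direct images under K\"ahler morphisms}, Algebr. Geom. 9 (2022).

\bibitem{N} A. Nadel, \emph{Multiplier ideal sheaves and K\"ahler--Einstein metrics of positive scalar curvature}, Ann. of Math. 132 (1990).

\bibitem{OT} T. Ohsawa, K. Takegoshi, \emph{On the extension of $L^2$ holomorphic functions}, Math. Z. 195 (1987).

\bibitem{Sh} V. V. Shokurov, \emph{Three-dimensional log perestroikas}, Izv. Ross. Akad. Nauk Ser. Mat. 56 (1992).

\bibitem{W} X. Wu, \emph{On the hard Lefschetz theorem for pseudoeffective line bundles}, Internat. J. Math. 32 (2021).

\end{thebibliography}

\end{document}
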